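\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
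\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}

\title{Heights of Noether--Lefschetz Points in Pencils of Abelian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History and main results}

This paper bounds the heights of the curves with extra endomorphisms in a one-parameter family of curves of genus two. View $\PP^6$ as the space of binary sextics. For a separable sextic $f$, let $J_f$ be the Jacobian of $y^2=f$.

\begin{theorem}\label{thm:sextic}
Let $Y\subset\PP^6$ be an irreducible closed curve over $\Qbar$ that contains no sextic with a root of multiplicity at least three. Suppose that the geometric generic sextic of $Y$ is separable and that its Jacobian has endomorphism ring $\Z$. If $f\in Y(\Qbar)$ is separable and $\End(J_f)\neq\Z$, then
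$$h(f)\leq c\,[\Q(f):\Q]^{\kappa}.$$
Moreover, $J_f$ has a non-scalar symmetric endomorphism whose square is an integer at most $c\,[\Q(f):\Q]^{\kappa}$. Here $c$ depends only on $Y$, and $\kappa$ is absolute.
\end{theorem}

Sextics with a triple root have codimension two, so the theorem applies to a general pencil. It also applies to $y^2=g(x)(x-t)$ for every separable quartic $g$. The second assertion says that Galois orbits in the intersection of $Y$ with the Humbert surfaces grow like a power of the least discriminant.

Masser \cite{Masser} showed that the fibres with extra endomorphisms in a family of abelian varieties are sparse. Ellenberg--Elsholtz--Hall--Kowalski \cite{EEHK} proved that $y^2=g(x)(x-t)$ has finitely many non-simple fibres over a given number field. They also gave a counting bound, which was later generalized by Fu \cite{Fu}. Finiteness in bounded degree follows from the work of Ellenberg--Hall--Kowalski \cite{EHK} and of Cadoret--Tamagawa \cite{CT}. These finiteness theorems rest on theorems of Faltings, and they give no bound for the heights.

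Height bounds have come from the $G$-function method of Andr\'e \cite[Ch.~X]{Andre}, developed by Daw--Orr \cite{DO1,DO2,DO3}. Recent preprints push that method to the Zilber--Pink conjecture for curves in $\cA_2$ \cite{OAI} and in $Y(1)^3$ \cite{Papas}. For abelian surfaces, all of this concerns special subvarieties of codimension at least two. Real multiplication and splitting are conditions of codimension one, and they hold for infinitely many fibres. In codimension one, Habegger \cite{Habegger} bounded the height of isogenous points on those curves in $Y(1)^2$ whose two coordinates have different degrees. We know of no earlier bound of the shape of Theorem \ref{thm:sextic} for real multiplication.

The same argument treats the analogous question on Hilbert modular surfaces.

\begin{theorem}\label{thm:hilbert}
Let $F$ be a real quadratic field, and let $S_F$ be the coarse moduli space of principally polarized abelian surfaces with real multiplication by $\cO_F$. Let $Y\subset S_F$ be an irreducible closed curve over $\Qbar$ of geometric genus zero. Suppose that $Y$ is not complete and is not a Hirzebruch--Zagier curve. Then every $s\in Y(\Qbar)$ lying on a Hirzebruch--Zagier curve satisfies $h(s)\leq c\,[\Q(s):\Q]^{\kappa}$. Here $c$ depends only on $Y$ and the chosen Weil height $h$, and $\kappa$ is absolute.
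\end{theorem}

Both theorems are cases of Theorem \ref{thm:main}. As an application we prove the part of the Zilber--Pink conjecture in $\cA_2\times\cA_2$ that concerns products of two Humbert surfaces, for curves with one projection as above.

\begin{theorem}\label{thm:zp}
Let $Y$ be as in Theorem \ref{thm:sextic}, and let $C\to Y$ be a non-constant map from an irreducible curve over $\Qbar$ into the separable locus. Let $A'\to C$ be a non-isotrivial family of principally polarized abelian surfaces. Suppose that its geometric generic fibre has endomorphism ring $\Z$ and is not isogenous to that of $J$. Then there are only finitely many $s\in C(\CC)$ with both $\End(J_s)\neq\Z$ and $\End(A'_s)\neq\Z$.
\end{theorem}

For example, let $g_1,g_2$ be separable quartics over $\Qbar$ with different sets of roots. Then for only finitely many complex $t$ do the Jacobians of $y^2=g_1(x)(x-t)$ and $y^2=g_2(x)(x-t)$ both have an extra endomorphism.

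\subsection{Method of proof}

Let $\alpha$ be a symmetric endomorphism of the fibre at $s$, with $\alpha^2=D$. In our families the Lie algebra bundle is projectively trivial, so the tangent map of $\alpha$ is a well-defined $2\times2$ matrix $a$ of algebraic numbers. In an arbitrary frame this matrix would have height comparable to $h(s)$. The main observation is that in the projectively constant frame its height is only logarithmic in $D$, $h(s)$ and the degree of $s$. Indeed, $\alpha$ has bounded norm for the N\'eron and Hodge metrics, and these metrics are now carried by a trivial bundle.

We then write $h(s)$ as a sum, over all places, of the proximity of $s$ to one degenerate fibre. There are three kinds of places:

\begin{itemize}
\item At almost all finite places, $\alpha$ respects the toric part of the degeneration. This gives one power series equation, independent of the place, whose leading coefficient has small height.
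\item At an archimedean place, closeness to the degenerate fibre makes a linear form in its periods very small. The coefficients have small height, so lower bounds for linear forms in logarithms apply.
\item At the remaining finite places the same happens with the period of a Tate curve. We prove the approximation measure needed for it.
\end{itemize}

The result is a bound for $h(s)$ that is polynomial in the degree and in $\log D$. The endomorphism estimate of Masser--W\"ustholz then removes $D$.

The use of non-archimedean uniformization to get a relation that holds at almost all places is due to Daw--Orr \cite{DO3}. Linear forms in logarithms near a cusp were used for CM points by Andr\'e \cite{Andre98}, K\"uhne \cite{Kuhne} and Bilu--Masser--Zannier \cite{BMZ}. The deduction of Theorem \ref{thm:zp} follows the Pila--Zannier strategy, in the form given by Habegger--Pila \cite{HP}.

\subsection{Scope}

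We do not treat every curve in $\cA_2$. The proof needs a degenerate fibre and the condition on the Lie algebra bundle in Definition \ref{def:admissible}. We also do not obtain a bound $h(s)\ll\log 2D$ free of the degree, which would be the analogue of Habegger's conjecture in \cite{Habegger}. The Diophantine inputs to Theorem \ref{thm:main} are all effective, but we have not computed the constants.

\subsection{Organization of the paper}

In \S\ref{S-families} we define admissible families and check that the families of Theorems \ref{thm:sextic} and \ref{thm:hilbert} are admissible. In \S\ref{S-tangent} we bound the height of the tangent map. In \S\ref{S-cusp} we describe the periods near a degenerate fibre, and in \S\ref{S-measures} we give the transcendence measures. The height bound is proved in \S\ref{S-height}, and Theorem \ref{thm:zp} in \S\ref{S-zp}.

\section{Families of Abelian Surfaces}\label{S-families}

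\subsection{Notation}

\begin{itemize}
\item $K$ is a number field over which all fixed data are defined. We enlarge it freely.
\item For a place $v$ of $K$, the field $\CC_v$ is the completion of $\overline{K_v}$. Its absolute value extends the usual real or $p$-adic one on $\Q$.
\item If $L/K$ is finite and $w\mid v$, we regard $L$ as a subfield of $\CC_v$ through $w$. We put $n_w=[L_w:\Q_w]/[L:\Q]$.
\item Heights are absolute and logarithmic. \emph{Liouville's inequality} is the bound $\log|\beta|_w\geq-[L:\Q]\,h(\beta)$ for $\beta\in L^\times$.
\item The letters $c,c_i$ and the constants implied by $\ll$ depend on the family and on fixed choices. They never depend on the point $s$ or on an endomorphism of its fibre. The letter $\kappa$ is an absolute constant. All of these may change from line to line.
\end{itemize}

\subsection{Admissible families}

\begin{definition}
A \emph{family} is a semi-abelian scheme $\cA\to X$ over a smooth projective connected curve over $\Qbar$, whose generic fibre is a non-isotrivial principally polarized abelian surface. We require the geometric endomorphism algebra of the generic fibre to be $\Q$ (\emph{Siegel type}) or a real quadratic field $F$ (\emph{Hilbert type}).

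A \emph{cusp} is a point of $X$ whose fibre is not proper, and $X^\circ$ is the complement of the cusps. A point $s\in X^\circ(\Qbar)$ is a \emph{Noether--Lefschetz point} if the Picard number of $\cA_s$ exceeds that of the geometric generic fibre.
\end{definition}

Our statements are insensitive to replacing $X$ by a finite cover. Put $\ft=\Lie(\cA/X)$. For Hilbert type we may thus fix an endomorphism $\delta$ of $\cA$ that generates $F$ and has $\delta^2\in\Z$. It is symmetric for the Rosati involution, and it splits $\ft$ into two eigenbundles $\cL_1\oplus\cL_2$ of rank one.

\begin{definition}\label{def:admissible}
A family is \emph{admissible} if it has a cusp and, after a finite cover, one of the following holds:
\begin{enumerate}
\item[(B)] $\ft\cong\cM\oplus\cM$ for a line bundle $\cM$;
\item[(U)] the family is of Hilbert type and $\deg\cL_1\neq\deg\cL_2$.
\end{enumerate}
\end{definition}

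\begin{lemma}\label{lem:sextic}
A curve $Y$ as in Theorem \ref{thm:sextic} has a finite cover carrying an admissible family of Siegel type whose proper fibres are the $J_f$.
\end{lemma}

\begin{proof}
Choose a finite cover $X\to Y$, with $X$ smooth, on which $\cO(1)$ pulls back to $\cM^{-2}$ for a line bundle $\cM$. The equation $y^2=f$ defines a double cover $\mathcal C$ of $\PP^1\times X$. Since there are no triple roots, $\pi:\mathcal C\to X$ is a family of stable curves of genus two. Hence $\cA=\Pic^0(\mathcal C/X)$ is semi-abelian, and
$$\ft=R^1\pi_*\cO_{\mathcal C}=H^1(\PP^1,\cO(-3))\otimes\cM\cong\cM\oplus\cM.$$
The complete curve $Y$ meets the discriminant hypersurface. Over such a point the fibre of $\mathcal C$ is either irreducible and nodal, or a union of two lines meeting in three points. In both cases the point is a cusp. In particular the family is not isotrivial.
\end{proof}

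\begin{lemma}\label{lem:hilbert}
A curve $Y$ as in Theorem \ref{thm:hilbert} has a finite cover whose completion carries an admissible family of Hilbert type with moduli curve $Y$.
\end{lemma}

\begin{proof}
Choose a Galois cover $X\to\PP^1$ of the smooth completion of $Y$, with group $\Gamma$, over which the abelian surface exists and has semistable reduction. The resulting family is of Hilbert type because $Y$ is not a Hirzebruch--Zagier curve. It has a cusp because $Y$ is not complete.

For $\sigma\in\Gamma$, the families $\sigma^*\cA$ and $\cA$ become $\cO_F$-linearly isomorphic over a finite cover. So the class of $\cL_1\otimes\cL_2^{-1}$ in $\Pic(X)\otimes\Q$ is $\Gamma$-invariant. Taking norms, this class comes from $\PP^1$. If its degree is non-zero then (U) holds. Otherwise $\cL_1\otimes\cL_2^{-1}$ is torsion, and (B) holds on an \'etale cover.
\end{proof}

\subsection{Special endomorphisms}

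Fix a family, and a Weil height $h\geq1$ on $X$ attached to an ample divisor. For $s\in X^\circ(\Qbar)$ put $d(s)=[K(s):\Q]$. The stable Faltings height satisfies $h_F(\cA_s)\ll h(s)$.

\begin{definition}
An endomorphism $\alpha\neq0$ of $\cA_s$ is \emph{special} if it is Rosati-symmetric, has trace zero, and, for Hilbert type, anticommutes with $\delta$.
\end{definition}

A symmetric endomorphism acts on $\ft_s\otimes\CC$ as a self-adjoint operator for the Hodge metric. If it has trace zero, its two real eigenvalues are opposite. So a special $\alpha$ satisfies $\alpha^2=D$ for a positive integer $D=D(\alpha)$, and it multiplies Hodge norms by $\sqrt D$.

We use the following endomorphism estimate. The dependence on the degree is discussed in \cite[\S6]{MW}, and explicit versions are in \cite{GR}.

\begin{theorem}[Masser--W\"ustholz \cite{MW}]\label{thm:MW}
Let $A$ be a principally polarized abelian surface over a number field of degree $d$. The lattice $\End(A_{\Qbar})$, with the Rosati form $\tr(\beta\beta^\dagger)$, has discriminant at most $c\max(d,h_F(A))^\kappa$, where $c$ and $\kappa$ are absolute.
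\end{theorem}

\begin{corollary}\label{cor:MW}
At a Noether--Lefschetz point $s$ there is a special endomorphism $\alpha$ with $D(\alpha)\ll(d(s)h(s))^\kappa$.
\end{corollary}

\begin{proof}
The symmetric elements of $\End(\cA_s)\otimes\Q$ form a space whose dimension is the Picard number. For traceless symmetric $\beta$ and $\beta'$, the element $\beta\beta'+\beta'\beta=(\beta+\beta')^2-\beta^2-\beta'^2$ is a scalar. So two such elements anticommute exactly when they are orthogonal. It follows that the special endomorphisms span a non-zero subspace.

The orthogonal projection onto this subspace is obtained by applying $\beta\mapsto\frac12(\beta+\beta^\dagger)$, then $\beta\mapsto\beta-\frac14\tr\beta$, and then, for Hilbert type, $\beta\mapsto\frac12(\beta-\delta\beta\delta^{-1})$. Thus it has a fixed denominator.

The Rosati form is integral and positive definite. By Theorem \ref{thm:MW} and Minkowski's second theorem, $\End(\cA_s)\otimes\Q$ has a basis of endomorphisms of norm $\ll(d(s)h(s))^\kappa$. One of them has non-zero projection, and we clear its denominator.
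\end{proof}

\subsection{Monodromy}

Fix an embedding $\Qbar\subset\CC$. Let $V$ be the first rational homology of a proper fibre, and let $H$ be the identity component of the Zariski closure of the monodromy group.

\begin{lemma}\label{lem:monodromy}
For Siegel type $H=\Sp(V)$, and for Hilbert type $H=\Res_{F/\Q}\SL_2$.
\end{lemma}

\begin{proof}
By the classification of Mumford--Tate groups of abelian surfaces, these are the derived groups of the generic Mumford--Tate groups. They are almost $\Q$-simple, and $H$ is normal in them \cite{Andre92}. Finally, $H\neq1$ because the family is not isotrivial.
\end{proof}

\section{The Height of the Tangent Map}\label{S-tangent}

Until the end of \S\ref{S-height} we fix an admissible family, a point $s\in X^\circ(\Qbar)$, and a special endomorphism $\alpha$ of $\cA_s$. We put
$$d=d(s),\qquad h=h(s),\qquad D=D(\alpha),\qquad \ell=\log(3Ddh).$$
All endomorphisms of $\cA_s$ are defined over the field $L=K(s,\cA_s[3])$ \cite{Silverberg}, and $[L:\Q]\ll d$. Let $a\in\End(\ft_s)$ be the tangent map of $\alpha$.

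By Gabber's lemma \cite{Gabber}, we may replace $X$ by a finite cover and assume that it has a normal proper model $\cX$ over $\cO_K$ to which $\cA$ extends as a semi-abelian scheme. This gives a model of $\End(\ft)$, and hence norms at the finite places. At the archimedean places we choose continuous norms on $\End(\ft)$ over the complete curve.

For each complex embedding, cover $X^\circ(\CC)$ by finitely many \emph{charts}. Each chart is either a relatively compact disc or a sector of a small punctured disc around a cusp. On each chart fix a flat symplectic basis of the integral homology.

\begin{lemma}\label{lem:norms}
At finite places of $L$ we have $\|a\|_w\leq1$. At archimedean places, $\|a\|_w$ and the entries of the matrix of $\alpha$ on homology are $\ll\sqrt D\,dh$.
\end{lemma}

\begin{proof}
The point $s$ extends to an $\cO_L$-point of $\cX$, and $\alpha$ extends to the pulled back semi-abelian scheme \cite[I.2.7]{FC}. This proves the first claim.

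Let $w$ be archimedean. Let $\lambda\geq1$ be, up to a bounded error, minus the logarithm of the distance from $s$ to the cusps at $w$. Local heights are bounded below by a fixed adelic constant and $n_w\gg1/d$, so $\lambda\ll dh$.

Near a cusp, the imaginary part of the period matrix is $\lambda$ times a constant semi-definite matrix, plus a bounded term. So the Hodge metric on $\ft$ lies between $c^{-1}\lambda^{-1}$ and $c$ times a fixed continuous hermitian metric, and the flat basis vectors have Hodge norm $\ll\lambda^{1/2}$ (compare \cite[V.4.5]{FC}). Since $\alpha$ multiplies Hodge norms by $\sqrt D$, we get $\|a\|_w\ll\sqrt{D\lambda}$. Up to sign, the entries of the matrix on homology are intersection numbers $\langle\alpha\gamma,\gamma'\rangle$ of basis vectors. These are $\ll\sqrt D\lambda$.
\end{proof}

This lemma does not use admissibility. The next one is Habegger's argument \cite{Habegger}.

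\begin{lemma}\label{lem:unbalanced}
In case (U) we have $h\ll\ell$.
\end{lemma}

\begin{proof}
The map $a$ is invertible and exchanges $\cL_1$ and $\cL_2$. One of $\Hom(\cL_1,\cL_2)$ and $\Hom(\cL_2,\cL_1)$ has negative degree; call it $\mathcal N$. The component of $a$ in $\mathcal N_s$ is non-zero. Computing the height with this vector, Lemma \ref{lem:norms} gives $h_{\mathcal N}(s)\geq-c\ell$. As $\mathcal N^{-1}$ is ample, the claim follows.
\end{proof}

From now on we assume (B), and fix an isomorphism $\ft\cong\cM\oplus\cM$. Then $\End(\ft)=M_2(\cO_X)$, so $a\in M_2(L)$. For Hilbert type, $\delta$ acts by a constant matrix, which we may take to be diagonal. Let $\fa\subset M_2$ be the space of traceless matrices for Siegel type, and of matrices with zero diagonal for Hilbert type. Thus $0\neq a\in\fa(L)$.

\begin{proposition}\label{prop:small}
There is a fixed positive integer $N_0$ such that $N_0a$ has integral entries. At every archimedean place the entries of $a$ are at most $e^{c\ell}$. In particular they have height $\ll\ell$.
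\end{proposition}

\begin{proof}
The four coordinate functions on $\End(\ft)$ are regular on the whole generic fibre of $\cX$. So a fixed integer multiple of each extends to the model, and each is bounded for the chosen archimedean norms. Now apply Lemma \ref{lem:norms}.
\end{proof}

\section{Toric Periods at a Cusp}\label{S-cusp}

\subsection{Uniformization}

Fix a cusp $\fc\in X(K)$, a local parameter $x\in K(X)$ at $\fc$, and a rational section of $\cM$ that generates it at $\fc$. The section gives a frame of $\ft$ near $\fc$. Identify the toric part of $\cA_\fc$ with $\Gm^r$, where $r\in\{1,2\}$. For Hilbert type $r=2$, because $F$ acts on the rational character group.

Let $\Sigma$ be a finite set of places of $K$ containing those that divide $N_0\infty$, and let $\cO$ be the ring of $\Sigma$-integers. We take $\Sigma$ so large that the following hold over $\cO$:
\begin{itemize}
\item $\cX$ is smooth, the cusps extend to disjoint sections, and $\cA$ is proper away from them;
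\item along the section $\fc$, the function $x$ is a parameter and our frame is a basis of $\ft$;
\item $\cA_\fc$ is an extension of an abelian scheme by $\Gm^r$.
\end{itemize}

A homomorphism from a torus to a smooth commutative group scheme lifts uniquely along nilpotent thickenings of an affine base \cite[IX.3.6]{SGA3}. We call this \emph{rigidity}. It lifts $\Gm^r\to\cA_\fc$ to every $\cO[x]/(x^n)$. The tangent maps of these lifts define a matrix
$$T(x)\in M_{2\times r}(\cO[[x]]),$$
and $T(0)$ has rank $r$.

For $v\notin\Sigma$, let $U_v\subset X(\CC_v)$ be the residue disc of $\fc$. For $v\in\Sigma$, let $U_v$ be a small disc around $\fc$ with coordinate $x$; we will shrink these finitely many discs when needed. We collect what we need from the theory of degenerations.

\begin{proposition}\label{prop:unif}
The series $T$ converges on every $U_v$, and the following hold.
\begin{enumerate}
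\item Let $v$ be archimedean. The columns of $2\pi iT$ are the periods of a basis of the saturated lattice $W$ of vanishing cycles.
\item Let $v$ be finite. There are $r_v\in\{r,2\}$ and a $2\times r_v$ matrix $T_v$ of analytic functions on $U_v$, whose first $r$ columns are $T$, with the following property. For each algebraic $s'\in U_v$, the matrix $T_v(s')$ is the tangent map of the maximal torus $\Gm^{r_v}$ in the $v$-adic completion of $\cA_{s'}$. If $v\notin\Sigma$ then $r_v=r$.
\item Let $v$ be finite with $r_v=2$. There is a symmetric $2\times2$ matrix $q^{(v)}$ of non-zero meromorphic functions on $U_v$ such that, for $s'\neq\fc$, the polarized surface $\cA_{s'}$ is the quotient of $\Gm^2$ by the lattice generated by the columns of $q^{(v)}(s')$.
\item Let $r=2$. There are a positive definite symmetric $N\in M_2(\Z)$ and a symmetric matrix $u$ with entries in $\cO[[x]]^\times$, such that $q_{ij}=x^{N_{ij}}u_{ij}(x)$ serves as $q^{(v)}$ for every $v\notin\Sigma$. At archimedean places $u$ converges, and
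$$T(x)\cdot\big(2\pi iI,\ N\log x+\log u(x)\big)$$
is the period matrix of a symplectic basis. Here logarithms are taken entrywise.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), the vanishing cycles define an analytic family of homomorphisms $(\CC^\times)^r\to\cA$ over a disc, which at $\fc$ is the inclusion of the toric part. Its Taylor expansion is the algebraic lift. Indeed, two lifts that agree modulo $x^n$ differ modulo $x^{n+1}$ by a holomorphic homomorphism from $(\CC^\times)^r$ to a vector group, and any such map is zero.

For (2), let $R$ be the completed local ring of $\cX$ at the reduction of $\fc$. After an unramified extension, the toric part of the closed fibre is split, of rank $r_v$ say. By rigidity it lifts to a torus $\TT_v$ in the formal completion of $\cA$ over $R$. The entries of its tangent map are analytic near $\fc$, because elements of $R$ are. A point $s'\in U_v$ gives a local homomorphism from $R$, under which $\TT_v$ specializes to the maximal torus.

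It remains to compare with $T$. Let $\fp\subset R$ be the ideal of the section $\fc$. The toric part of $\cA_\fc$ extends to a subtorus over $R/\fp$ \cite[I.2.9]{FC}. Its reduction determines a subtorus $\TT'\cong\Gm^r$ of $\TT_v$, and we choose coordinates in which $\TT'$ is the product of the first $r$ factors. By rigidity the subtorus lifts uniquely to each $R/\fp^n$. By uniqueness, the completion of this lift is $\TT'$ modulo $\fp^n$, and its generic fibre is the lift modulo $x^n$ that defines $T$. So the first $r$ columns of $T_v$ have Taylor series $T$.

Statements (3) and (4) are the Mumford--Faltings--Chai uniformization in the totally degenerate case. We apply it over $R$ and over $\cO[[x]]$ respectively. It is compatible with base change and with the complex uniformization; see \cite[III.7.1 and IV.5--6]{FC}. In (4), the $q_{ij}$ are units of $\cO[[x]][1/x]$ because $\cA$ is proper over that ring.
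\end{proof}

\subsection{Functional independence}

Put $E=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. To $a\in\fa$ we attach the following power series, which depend linearly on $a$:
\begin{itemize}
\item If $r=1$, put $Q_a(x)=\det\big(T(x),aT(x)\big)$.
\item If $r=2$, put $S=TN\,{}^tT$ and $Q_a(x)=(aS)_{12}-(aS)_{21}$. Also put $b_a(x)=T(x)^{-1}aT(x)$.
\end{itemize}

\begin{proposition}\label{prop:nonzero}
There is an integer $k_0$ with the following property. For every non-zero $a\in\fa(\Qbar)$:
\begin{enumerate}
\item the series $Q_a$ has a non-zero coefficient of index at most $k_0$;
\item if $r=2$, some coefficient of $b_a$ of index $k$, with $1\leq k\leq k_0$, is not a scalar multiple of $NE$.
\end{enumerate}
\end{proposition}

\begin{proof}
The conditions are linear in $a$, and $\fa$ has finite dimension. So it suffices to prove both statements with no bound on the index. We work over $\CC$.

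Let $\Omega(x):V_\CC\to\CC^2$ be the period map in our frame; it is surjective. The frame is given by rational sections and $a$ is constant. Hence a linear identity between periods remains true when the cycles are moved by monodromy. It therefore remains true when they are moved by any element of the linear span of $H(\CC)$. By Lemma \ref{lem:monodromy}, this span is $\End(V_\CC)$ for Siegel type. For Hilbert type it is $\End(V_1)\times\End(V_2)$, where $V_1,V_2$ are the eigenspaces of $\delta$. In that case $\Omega$ maps $V_i$ onto the $i$-th coordinate axis.

\medskip\noindent\emph{Step 1: Statement (1) for $r=1$.}
The family is of Siegel type. If $Q_a=0$, then $T(x)$ is always an eigenvector of the non-scalar matrix $a$, so it spans a constant line. A fixed non-zero linear form then kills the period of the vanishing cycle. By monodromy it kills all periods, which contradicts the surjectivity of $\Omega$.

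\medskip\noindent\emph{Step 2: Statement (1) for $r=2$.}
Let $\gamma_1,\gamma_2$ be the basis of $W$, and put $\mathbf n=\sum N_{ij}\gamma_i\otimes\gamma_j$. Then $(2\pi i)^2S=(\Omega\otimes\Omega)(\mathbf n)$. Under $\Sym^2V\cong\mathfrak{sp}(V)$, the tensor $\mathbf n$ is, up to sign, the logarithm of the local monodromy. It is a non-zero rational element of the $\Q$-simple algebra $\Lie H$, so its monodromy translates span $\Lie H$.

If $Q_a=0$, it follows that $aS'$ is symmetric for every $S'$ in the image of $\Lie H_\CC$ under $\Omega\otimes\Omega$. For Siegel type this image consists of all symmetric matrices, so $a$ is scalar. For Hilbert type it consists of all diagonal matrices, so $a$ is diagonal. In both cases $a\in\fa$ forces $a=0$.

\medskip\noindent\emph{Step 3: Statement (2).}
Suppose that $b_a(x)=b_0+f(x)NE$ with $f(0)=0$. The determinant of $b_a$ is the constant $\det a$, and $\det(NE)\neq0$. So $f$ satisfies a non-trivial quadratic equation over $\CC$, and hence $f=0$.

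Regard $b_0$ as an endomorphism of $W_\CC$. Then $a\Omega\gamma=\Omega b_0\gamma$ for $\gamma\in W_\CC$. Therefore
$$a\,\Omega\,g\gamma=\Omega\,g\,b_0\gamma$$
for every $g$ in the span of $H(\CC)$.

For Siegel type, $b_0$ is conjugate to $a$ and so is not scalar. Choose $\gamma$ with $\gamma$ and $b_0\gamma$ independent. Then choose $g$ with $g\gamma=0$ and $\Omega gb_0\gamma\neq0$. This is a contradiction.

For Hilbert type, let $\gamma$ span $W_\CC\cap V_i$, and let $g$ be the projection onto $V_i$. Since $T$ is invertible, $\Omega\gamma$ spans the $i$-th axis. The identity shows that $a$ preserves this axis. Doing this for $i=1,2$ shows that $a$ is diagonal, so $a=0$.
\end{proof}

\section{Transcendence Measures}\label{S-measures}

\subsection{Archimedean periods}

We need only a weak form of the lower bound for linear forms in logarithms on commutative groups. It is due to Philippon--Waldschmidt \cite{PW}; see Gaudron \cite{Gaudron} for sharper bounds.

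\begin{theorem}\label{thm:LFL}
Let $G$ be a connected commutative algebraic group of dimension $n$ over $\Qbar\subset\CC$, and fix coordinates on $\Lie G$ over $\Qbar$. Let $(z_1,\dots,z_n)\in\Lie G(\CC)$ have algebraic exponential. There are $c$, depending on these data, and $\kappa$, depending only on $n$, with the following property. Suppose that $\beta_0,\dots,\beta_n$ lie in a number field of degree at most $d$ and have height at most $\ell$, where $\ell\geq1$. Then $\Lambda=\beta_0+\sum\beta_jz_j$ is either zero or satisfies
$$\log|\Lambda|\geq-c\,(d\ell)^\kappa.$$
\end{theorem}

We also use the transcendence of $\pi$, and Schneider's theorem \cite{Schneider} that $\omega/\pi$ is transcendental for every non-zero period $\omega$ of an invariant differential on an elliptic curve over $\Qbar$.

\subsection{The period of a Tate curve}

The number $\theta$ below is transcendental by a theorem of Bertrand \cite{Bertrand}. We prove a quantitative version by Gel'fond's method. In this subsection $d$ and $\ell$ are arbitrary.

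\begin{proposition}\label{prop:tate}
Let $B/K$ be an elliptic curve with a non-zero invariant differential $\eta$. Let $v$ be a finite place at which $j(B)$ is not integral. Let $\varepsilon:\CC_v^\times\to B(\CC_v)$ be the Tate uniformization, and write $\varepsilon^*\eta=\theta\,dt/t$. If $\beta\in\CC_v$ is algebraic of degree at most $d$ and height at most $\ell$, where $\ell\geq1$, then
$$\log|\theta-\beta|\geq-c\,d^{10}\ell^3.$$
\end{proposition}

\begin{proof}
We may assume that $|\theta-\beta|<|\theta|$, so $\beta\neq0$. After enlarging $K$ and rescaling $\eta$, the curve is $y^2=g(z)$, with $g$ monic and with all its roots in $\cO_K$, and $\eta=dz/2y$. Let $\partial=2y\partial_z+g'(z)\partial_y$ be the dual vector field. For a scalar $\mu$, put $\partial_\mu=t\partial_t+\mu\partial$ on $\Gm\times B$. The point $o=(-1,\varepsilon(-1))$ has coordinates in $\cO_K$, because $\varepsilon(-1)$ has order two.

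Let $M=\lceil Cd^4\ell\rceil$, with $C$ a large constant. For $P\in\Z[t,z]$ of degree at most $M$ in each variable, put
$$f_k(\mu)=(-1)^k\left(\binom{\partial_\mu}{k}P\right)(o).$$
Then $k!f_k\in\cO_K[\mu]$ has degree at most $k$. At archimedean places its coefficients are at most $c^M(c(M+k))^k$ times the largest coefficient of $P$. Since $t^k(d/dt)^k=k!\binom{t\,d/dt}{k}$, we have
$$P\big(t,z(\varepsilon(t))\big)=\sum_{k\geq0}f_k(\theta)(t+1)^k.$$

\medskip\noindent\emph{Step 1: The auxiliary polynomial.}
Put $n=\lfloor M^2/(2[K(\beta):\Q])\rfloor$, so that $n\gg M^2/d$. By Siegel's lemma \cite[\S2.9]{BG}, there is $P\neq0$ with $f_k(\beta)=0$ for all $k<n$, whose coefficients have logarithmic size $\ll M^2(\ell+\log M)$.

\medskip\noindent\emph{Step 2: A zero estimate.}
Let $k$ be the least index with $f_k(\beta)\neq0$. It is the order of $P$ along the formal trajectory of $\partial_\beta$ through $o$. We claim that $k\leq7M^2$.

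The polynomial $P$ defines an effective divisor $Z=\sum m_iZ_i$ on $\PP^1\times B$ of bidegree $(M,2M)$. Thus $Z^2=4M^2$ and $\sum m_i\leq3M$. Let $Z_i$ be a component through $o$, with local equation $p$. The field $\partial_\beta$ is regular on $\PP^1\times B$, so $\partial_\beta p$ defines a global section of $\cO(Z_i)|_{Z_i}$.

This section is non-zero. Otherwise $Z_i$ would be the closure of a coset of a one-dimensional subgroup tangent to $\partial_\beta$. But the only connected one-dimensional subgroups of $\Gm\times B$ are the two factors, and $\beta\neq0$.

Hence the ideal $(p,\partial_\beta p)$ has colength at most $Z_i^2$ at $o$. Restricting it to the trajectory shows that $p$ has order at most $1+Z_i^2$ there. All curves on the homogeneous surface $\PP^1\times B$ are nef, so $\sum m_iZ_i^2\leq Z^2$. This proves the claim.

It follows that $f_k(\beta)$ has height $\ll M^2(\ell+\log M)$. Liouville's inequality gives
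\begin{equation}\label{eq:lower}
\log|f_k(\beta)|\geq-c\,dM^2(\ell+\log M).
\end{equation}

\medskip\noindent\emph{Step 3: The analytic estimate.}
Let $q$ be the Tate parameter, and put
$$\Theta(t)=(1-t)\prod_{i\geq1}(1-q^it)(1-q^i/t).$$
Then $\Theta(qt)=-t^{-1}\Theta(t)$. Both $\Theta^2$ and $\Theta^2\cdot(z\circ\varepsilon)$ are analytic on $\CC_v^\times$. By the functional equation, for $\rho\geq1$ they are bounded by $e^{c_1\rho^2}$ on the annulus $|q|^\rho\leq|t|\leq|q|^{-\rho}$. Write
$$\Phi(t)=\Theta(t)^{2M}P\big(t,z(\varepsilon(t))\big)=\sum_{j\in\Z}\phi_jt^j.$$
As $P$ has integer coefficients, $|\phi_j|\leq e^{c_1M\rho^2}|q|^{\rho|j|}$.

Put $k'=\lfloor k/2\rfloor$, and let $\Xi$ be the coefficient of $(t+1)^k$ in $t^{k'}\Phi(t)$. Then
$$\Xi=\sum_{j\in\Z}\pm\binom{j+k'}{k}\phi_j.$$
The binomial coefficients are integers, and they vanish for $0\leq j+k'<k$. So only indices with $|j|\geq k/2\geq n/2$ contribute. Take $\rho=c_2n/M$ with $c_2$ small; this is at least $1$ when $C$ is large. We obtain $\log|\Xi|\leq-c_3M^3/d^2$.

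On the other hand $\Xi=\sum_{i\leq k}\vartheta_{k-i}f_i(\theta)$, where the $\vartheta_i$ are the Taylor coefficients of $t^{k'}\Theta^{2M}$ at $-1$. We have $|\vartheta_i|\leq1$ and $|\vartheta_0|=|2|^{2M}$. We also have $|f_i(\theta)-f_i(\beta)|\leq e^{ck}|\theta-\beta|$ for $i\leq k$, and $f_i(\beta)=0$ for $i<k$. Therefore
$$|f_k(\beta)|\leq e^{cM^2}\max\big(|\theta-\beta|,\ e^{-c_3M^3/d^2}\big).$$
The constants so far do not depend on $C$. For $C$ large, the second term in the maximum is too small to be compatible with \eqref{eq:lower}. Hence
$$\log|\theta-\beta|\geq-c\,dM^2(\ell+\log M)\geq-c\,d^{10}\ell^3.\qedhere$$
\end{proof}

\section{The Main Height Bound}\label{S-height}

We return to the notation of \S\ref{S-tangent} and \S\ref{S-cusp}, in case (B). For a place $w\mid v$ of $L$, put $\lambda_w=-\log|x(s)|_w$ if $s\in U_v$, and $\lambda_w=0$ otherwise. These are local heights for the ample divisor $\fc$, up to bounded errors above $\Sigma$. Hence
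\begin{equation}\label{eq:decomp}
h\ll1+\sum_wn_w\lambda_w.
\end{equation}
In bounding $\lambda_w$ we may assume that $s\in U_v$. We write $\xi=x(s)$, so $\xi\neq0$.

\begin{lemma}\label{lem:repulsion}
Let $f=\sum f_kx^k\in\CC_v[[x]]$ have first non-zero coefficient $f_j$, and suppose that $f(\xi)=0$.
\begin{enumerate}
\item If $|f_k|\leq AR^k$ for all $k$ and $|\xi|\leq1/(2R)$, then $|\xi|\geq|f_j|/(2AR^{j+1})$.
\item If $v$ is finite, $|f_k|\leq1$ for all $k$ and $|\xi|<1$, then $|\xi|\geq|f_j|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both follow from $f_j=-\sum_{k>j}f_k\xi^{k-j}$.
\end{proof}

Every series to which we apply part (1) is a linear combination of finitely many fixed convergent series, with coefficients at most $e^{c\ell}$. So we can take $A=e^{c\ell}$ and $R$ fixed, and we shrink the discs $U_v$ with $v\in\Sigma$ accordingly.

\subsection{Places outside $\Sigma$}

Let $w$ be any finite place with $s\in U_v$. The endomorphism $\alpha$ preserves the maximal torus of the $v$-adic completion of $\cA_s$. So there is $m\in M_{r_v}(\Z)$, depending on $w$, with
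\begin{equation}\label{eq:toric}
a\,T_v(\xi)=T_v(\xi)\,m,\qquad m^2=D.
\end{equation}
Suppose that $r_v=2$, and let $N_w$ be the positive definite matrix with entries $-\log|q^{(v)}_{ij}(s)|$. Since $\alpha$ is symmetric, it acts on the period lattice by ${}^tm$. Therefore
\begin{equation}\label{eq:adjoint}
mN_w=N_w\,{}^tm.
\end{equation}

\begin{proposition}\label{prop:good}
The sum of $n_w\lambda_w$ over the places $w$ not above $\Sigma$ is $\ll\ell$.
\end{proposition}

\begin{proof}
Let $w$ be such a place, with $s\in U_v$. We claim that $Q_a(\xi)=0$ in $\CC_v$. If $r=1$, this is \eqref{eq:toric}. If $r=2$, then $N_w=\lambda_wN$ by Proposition \ref{prop:unif}(4). So $mN$ is symmetric by \eqref{eq:adjoint}, and hence so is $aS(\xi)=T(\xi)\,mN\,{}^tT(\xi)$.

Let $\beta\in L$ be the first non-zero coefficient of $Q_a$. It does not depend on $w$. By Propositions \ref{prop:nonzero} and \ref{prop:small}, it has height $\ll\ell$. All coefficients of $Q_a$ are integral at $w$, so Lemma \ref{lem:repulsion}(2) gives $\lambda_w\leq-\log|\beta|_w$. The sum is therefore at most $h(\beta)$.
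\end{proof}

\subsection{Finite places in $\Sigma$}

When $r=2$, fix a basis over $\Q$ of the linear forms on $M_2$ that vanish on $NE$. By Proposition \ref{prop:nonzero}(2), there is a form $\varphi$ in this basis such that $\varphi(b_a(x))$ has a non-zero coefficient of some index $k$ with $1\leq k\leq k_0$.

\begin{proposition}\label{prop:bad}
If $w$ is a finite place above $\Sigma$, then $\lambda_w\ll(d\ell)^\kappa$.
\end{proposition}

\begin{proof}
We first show that the entries of $m$ have height $\ll\ell$. This is clear if $r_v=1$, so let $r_v=2$. On a small disc we have $N_w=\lambda_wN'+N''$ for fixed real symmetric matrices $N'$ and $N''$. The determinant is a non-zero polynomial in $\lambda_w$, so after shrinking $U_v$ it is $\gg1$. The eigenvalues of $N_w$ then lie between $c^{-1}\lambda_w^{-1}$ and $c\lambda_w$. By \eqref{eq:toric} and \eqref{eq:adjoint}, the matrix $N_w^{-1/2}mN_w^{1/2}$ is symmetric with square $D$. So the entries of $m$ are $\ll\sqrt D\lambda_w\ll\sqrt D\,dh$, as required.

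\medskip\noindent\emph{Case 1: $r=2$.}
By \eqref{eq:toric}, the series $\varphi(b_a(x)-m)$ vanishes at $\xi$. Its first non-zero coefficient has index at most $k_0$, lies in $L$, and has height $\ll\ell$. Liouville's inequality and Lemma \ref{lem:repulsion}(1) give $\lambda_w\ll d\ell$.

\medskip\noindent\emph{Case 2: $r=1$ and $Q_a(\xi)=0$.}
The same argument applies to $Q_a$. This case includes $r_v=1$.

\medskip\noindent\emph{Case 3: $r=1$ and $Q_a(\xi)\neq0$.}
Here $r_v=2$. The first column of \eqref{eq:toric} gives
\begin{equation}\label{eq:tateapprox}
Q_a(\xi)=m_{21}\det T_v(\xi),\qquad m_{21}\neq0.
\end{equation}
Let $B=\cA_\fc/\Gm$, an elliptic curve over $K$. The linear form $\eta=\det(T(0),\,\cdot\,)$ on $\Lie\cA_\fc$ descends to a non-zero invariant differential on $B$.

The quotient map extends to a map from the smooth model of $\cA_\fc$ to the N\'eron model of $B$. Compose its completion with the second cocharacter of the maximal torus. We get a homomorphism from the formal torus to the completed N\'eron model, which pulls $\eta$ back to $\det T_v(0)\,dt/t\neq0$. By rigidity it is non-trivial on the special fibre. So $B$ has multiplicative reduction at $v$, and the homomorphism is a non-zero multiple of the Tate uniformization. Thus $\det T_v(0)=m_0\theta$, where $m_0\neq0$ is a fixed integer and $\theta$ is as in Proposition \ref{prop:tate}.

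Put $\beta=Q_a(0)/(m_0m_{21})\in L$. It has height $\ll\ell$. Since $|m_{21}|_w\geq e^{-c\ell}$, equation \eqref{eq:tateapprox} gives $|\theta-\beta|_w\leq e^{c\ell}|\xi|_w$. Proposition \ref{prop:tate} now gives $\lambda_w\ll d^{10}\ell^3$.
\end{proof}

\subsection{Archimedean places}

\begin{proposition}\label{prop:arch}
If $w$ is archimedean, then $\lambda_w\ll(d\ell)^\kappa$.
\end{proposition}

\begin{proof}
Because $\alpha$ is symmetric, the form $\langle\alpha\gamma,\gamma'\rangle$ on homology is alternating. By Lemma \ref{lem:norms}, the entries of the matrix of $\alpha$ on homology have height $\ll\ell$.

\medskip\noindent\emph{Case 1: $r=1$.}
Let $\gamma$ generate $W$, and extend it to a basis $\gamma,\gamma_1,\gamma_2$ of $\gamma^\perp$. These cycles are invariant under the local monodromy. The periods $\Pi_1,\Pi_2$ of $\gamma_1,\gamma_2$ extend holomorphically to $x=0$, where they become periods of $\cA_\fc$. Put $\omega_j(x)=\det(T(x),\Pi_j(x))$. With $B$ and $\eta$ as in the previous proof, $\omega_1(0)$ and $\omega_2(0)$ are a basis of the periods of $\eta$ on $B$.

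Since $\langle\alpha\gamma,\gamma\rangle=0$, we can write $\alpha\gamma=\nu_0\gamma+\nu_1\gamma_1+\nu_2\gamma_2$ with $\nu_j\in\Z$. Take periods, and then take the determinant with $T$. We find that
$$f(x)=2\pi i\,Q_a(x)-\nu_1\omega_1(x)-\nu_2\omega_2(x)$$
vanishes at $\xi$.

If $\nu_1=\nu_2=0$, we conclude from Proposition \ref{prop:nonzero}(1), Liouville's inequality and Lemma \ref{lem:repulsion}(1). Otherwise $f(0)\neq0$ by Schneider's theorem. Apply Theorem \ref{thm:LFL} to $\Gm\times B^2$ and the vector $(2\pi i,\omega_1(0),\omega_2(0))$. It gives $\log|f(0)|\geq-c(d\ell)^\kappa$, and Lemma \ref{lem:repulsion}(1) gives the bound.

\medskip\noindent\emph{Case 2: $r=2$.}
Use the symplectic basis of Proposition \ref{prop:unif}(4). The first two columns of the matrix of $\alpha$ consist of a block $m\in M_2(\Z)$ above an antisymmetric block $\nu E$, with $\nu\in\Z$. Taking periods gives
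$$2\pi i\,b_a(\xi)=2\pi i\,m+\nu\big(N\log\xi+\log u(\xi)\big)E.$$
The form $\varphi$ kills the term in $\log\xi$. So the convergent series
$$f(x)=2\pi i\,\varphi\big(b_a(x)-m\big)-\nu\,\varphi\big(\log u(x)\cdot E\big)$$
vanishes at $\xi$.

The coefficients of $\log u(x)$ of positive index lie in $K$. By the choice of $\varphi$, some coefficient of $f$ of index at most $k_0$ has the form $2\pi i\beta+\beta'$ with $\beta,\beta'\in L$ and $\beta\neq0$. It is non-zero because $\pi$ is transcendental.

The first non-zero coefficient of $f$ therefore has index at most $k_0$. It is a linear form in $1$, $2\pi i$ and the three numbers $\log u_{ij}(0)$, with coefficients in $L$ of height $\ll\ell$. We conclude by Theorem \ref{thm:LFL} for $\Gm^4$ and Lemma \ref{lem:repulsion}(1).
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{thm:main}
Let $\cA\to X$ be an admissible family. Every Noether--Lefschetz point $s$ satisfies $h(s)\ll d(s)^\kappa$, and $\cA_s$ has a special endomorphism $\alpha$ with $D(\alpha)\ll d(s)^\kappa$. The exponent $\kappa$ is absolute.
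\end{theorem}

\begin{proof}
Choose $\alpha$ by Corollary \ref{cor:MW}, so that $\ell\ll\log(3dh)$. We have $h\ll(d\ell)^\kappa$. In case (U) this is Lemma \ref{lem:unbalanced}. In case (B) it follows from \eqref{eq:decomp} and Propositions \ref{prop:good}, \ref{prop:bad} and \ref{prop:arch}, since the weights $n_w$ above $\Sigma$ have bounded sum.

Now $\ell^\kappa\ll(dh)^{1/2}$, so $h\ll d^{2\kappa+1}$. Substituting this into Corollary \ref{cor:MW} bounds $D(\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:sextic} and \ref{thm:hilbert}]
By the classification of endomorphism algebras, an abelian surface in characteristic zero with $\End\neq\Z$ has Picard number at least two. The abelian surfaces on a Hirzebruch--Zagier curve have Picard number at least three. So in both theorems the points in question lift to Noether--Lefschetz points of the families in Lemmas \ref{lem:sextic} and \ref{lem:hilbert}. Passing to a fixed finite cover changes degrees and heights by bounded factors, and Theorem \ref{thm:main} applies.
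\end{proof}

\section{Simultaneous Jumps in Two Families}\label{S-zp}

We use the following form of the Pila--Wilkie theorem.

\begin{theorem}[{Habegger--Pila \cite[Cor.~7.2]{HP}}]\label{thm:HP}
Let $Z\subset\R^m\times\R^n$ be definable in $\R_{\mathrm{an},\exp}$, and let $\epsilon>0$. There is $c$ with the following property. Suppose that, for some $\mathcal H\geq1$, the points $(y,z)\in Z$ with $y\in\Z^m$ and $\|y\|_\infty\leq\mathcal H$ have more than $c\,\mathcal H^\epsilon$ distinct second coordinates. Then there is a continuous path $[0,1]\to Z$, real analytic on $(0,1)$, whose first component is semi-algebraic and whose second component is non-constant.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:zp}]
After a finite cover we have two families $\cA,\cA'$ of Siegel type over one curve $X$, and $\cA$ is admissible. Let $X^\circ$ now be the complement of the cusps of both. Humbert surfaces are defined over $\Qbar$ and contain neither moduli curve, so the points in question are algebraic. By Theorem \ref{thm:main} and Northcott's theorem, it suffices to bound their degrees.

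\medskip\noindent\emph{Step 1: The periods are algebraically independent.}
We claim that the joint monodromy group is Zariski dense in $\Sp_4\times\Sp_4$. If not, then by Lemma \ref{lem:monodromy} and Goursat's lemma its Lie algebra is the graph of an automorphism of $\mathfrak{sp}_4$. Over $\CC$ this automorphism is inner. So on a finite cover the homomorphisms between the two rational local systems form a space of dimension one. By the theorem of the fixed part, this space is a Hodge structure of weight zero, and hence of type $(0,0)$. This gives an isogeny between the generic fibres \cite[\S4.4]{Hodge2}, contrary to the hypothesis.

Let $\tau,\tau'$ be the two normalized period matrices on a chart. The Zariski closure of the image of $(\tau,\tau')$ in the product of the two Lagrangian Grassmannians is stable under monodromy. It is therefore the whole product. So the six entries of $\tau$ and $\tau'$ are algebraically independent over $\CC$.

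\medskip\noindent\emph{Step 2: Counting.}
Let $s$ be a Noether--Lefschetz point of both families, of degree $d$. Theorem \ref{thm:main} for $\cA$ gives $h(s)\ll d^\kappa$. Corollary \ref{cor:MW} then gives special endomorphisms of both $\cA_s$ and $\cA'_s$ with $D\ll d^\kappa$. The same holds at every conjugate of $s$ over $K$. By Lemma \ref{lem:norms}, the matrices of these endomorphisms on homology have entries $\ll d^\kappa$.

Such a matrix has the form $\left(\begin{smallmatrix}m&\nu'E\\ \nu E&{}^tm\end{smallmatrix}\right)$ with $\tr m=0$. Its compatibility with the period matrix $(I,\tau)$ is Humbert's relation
$$-\nu'-m_{21}\tau_{11}+2m_{11}\tau_{12}+m_{12}\tau_{22}+\nu\det\tau=0,$$
whose coefficients are not all zero. Write $\mathbf p(\tau)=(1,\tau_{11},\tau_{12},\tau_{22},\det\tau)$. For a chart $U$ put
$$Z_U=\big\{(y,y',z)\in(\R^5\setminus\{0\})^2\times U:\ y\cdot\mathbf p(\tau(z))=y'\cdot\mathbf p(\tau'(z))=0\big\}.$$
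On a sector, the periods are polynomials in the logarithm of the local parameter with convergent coefficients. So $Z_U$ is definable in $\R_{\mathrm{an},\exp}$.

Some chart $U$ contains $\gg d$ conjugates of $s$. Each of them is the last coordinate of a point of $Z_U$ whose other coordinates are integers $\ll d^\kappa$. If $d$ is large, Theorem \ref{thm:HP} with $\epsilon=1/(2\kappa)$ gives a path $(y,y',z)$ in $Z_U$ with $(y,y')$ semi-algebraic and $z$ non-constant.

\medskip\noindent\emph{Step 3: The contradiction.}
Work in the fraction field of the complex-valued real analytic functions on $(0,1)$. The entries of $y$ and $y'$ generate a field $k$ of transcendence degree at most one over $\CC$. The entries of $\tau\circ z$ satisfy a non-trivial polynomial equation over $k$, and so do those of $\tau'\circ z$. Hence these six functions have transcendence degree at most $2+2+1=5$ over $\CC$.

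So a non-zero polynomial in the entries of $\tau$ and $\tau'$ vanishes on a non-constant arc in $U$, and therefore on all of $U$. This contradicts Step 1. Thus $d$ is bounded, which proves the theorem.
\end{proof}

\end{document}
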